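# Roitman's theorem for arbitrary singularities and arbitrary modulus, in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a reduced projective scheme over an algebraically closed field of characteristic $p\ge0$. We prove that the kernel of the Albanese map on the Levine–Weibel Chow group of zero-cycles is uniquely divisible. In particular, Roitman's torsion theorem holds for $X$, including $p$-torsion, with no condition on the dimension or the singularities. We prove the same for Chow groups with an arbitrary, possibly non-reduced, modulus and for the Suslin homology of normal varieties. Resolution of singularities is not used.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p\ge 0$. For a reduced projective $k$-scheme $X$, let $A_0(X)$ be the degree-zero part of the Levine–Weibel Chow group. Let $\mathrm{Alb}(X)$ be its universal regular quotient, constructed by Esnault, Srinivas and Viehweg [ESV]. Over $\mathbb C$ it is an extension of the intermediate Jacobian $J^{\dim X}(X)$ by a vector group [ESV, Thm. 2], so the two have the same torsion.

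### Previous results

The map $A_0(X)\to \mathrm{Alb}(X)(k)$ is known to be bijective on torsion in the following cases:

- $X$ is smooth: Roitman [Ro], Bloch [Bl], and Milne [Mi] for the $p$-part.
- $X$ is a complex surface: Barbieri-Viale, Pedrini and Weibel [BPW].
- $k=\mathbb C$, in any dimension: Biswas and Srinivas [BS].
- The torsion is prime to $p$: Mallick [Ma].
- $X$ is normal: Krishna and Srinivas [KS].
- $X$ is a separably weakly normal surface: Krishna [Kr, Thm. 1.3].

For the Chow group with modulus $CH_0(X|D)$, with $X$ smooth and projective, the theorem is known for torsion prime to $p$, and for $p$-torsion when $D$ is reduced [BK, Kr].

For the Suslin homology of a normal variety it is known away from $p$ [SS, Ge]. Its $p$-part is known under resolution of singularities [Ge], and for varieties with a smooth projective compactification [GK, Thm. 1.7].

In all these results on $p$-torsion the Albanese group is semi-abelian. In general it has a unipotent part, which in characteristic $p$ consists entirely of torsion. To my knowledge this case has remained open, apart from results over finite fields and $\overline{\mathbb F}_p$ coming from class field theory (see [KeS]).

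### New results

**Theorem A.** *Let $X$ be any reduced projective $k$-scheme. The kernel of $A_0(X)\to\mathrm{Alb}(X)(k)$ is uniquely divisible. Hence for every $n\ge1$, including multiples of $p$,*
$$A_0(X)[n]\cong \mathrm{Alb}(X)(k)[n],\qquad A_0(X)/n\cong \mathrm{Alb}(X)(k)/n .$$

**Theorem B.** *Let $X$ be a proper $k$-scheme and $D$ any closed subscheme such that $U=X\setminus D$ is normal.*

1. *The group $CH_0(X|D)^0$ has a universal regular quotient $\mathrm{Alb}(X|D)$, and the kernel is uniquely divisible.*
2. *The kernel of the map from $H_0^S(U)^0$ to Serre's semi-abelian Albanese variety of $U$ is uniquely divisible.*
3. *If $p>0$, the Albanese map identifies $\ker\big(CH_0(X|D)\to H_0^S(U)\big)$ with the $k$-points of the unipotent radical of $\mathrm{Alb}(X|D)$.*

The main theorem of [BPW] is the torsion statement of Theorem A for complex surfaces. The main new content of both theorems is the $p$-primary part in characteristic $p$.

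Both follow from one general statement. A *variety* is an integral separated $k$-scheme of finite type, and points are closed points unless called generic. *Algebraic groups* are smooth, connected and commutative. We write $Z_0(U)^0$ for the zero-cycles of degree zero on each connected component of $U$.

A *pair* for $U$ consists of a proper scheme $X$ and a closed subscheme $D$ with $U=X\setminus D$. A *curve* in the pair is a morphism $\nu:\bar C\to X$ from a smooth projective connected curve, with image meeting $U$. Define:

- $R(X|D)$, generated by the cycles $\nu_*\operatorname{div}f$ with $f\equiv1 \bmod \nu^*D$;
- $R^S(U)$, generated by those with $f\equiv 1\bmod(\nu^*D)_{\rm red}$.

Then $CH_0(X|D)=Z_0(U)/R(X|D)$ and $H_0^S(U)=Z_0(U)/R^S(U)$.

A *family* on $U$ is a map $z(s)=\sum n_i[c_i(s)]$, where the $c_i:S\to U$ are morphisms from a variety $S$. Let $\partial z$ be the group generated by all $z(s)-z(s')$. Call a subgroup $R\subset Z_0(U)^0$ *connected* if it is a sum of groups $\partial z$. Call it *admissible* if it is connected and contains $R(X|D)$ for some pair for $U$.

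A homomorphism $a:Z_0(U)^0/R\to G(k)$ is *regular* if $u\mapsto a([u]-[u_0])$ is a morphism on each component of $U$, where $u_0$ is a base point of that component.

**Theorem C.** *Let $U$ be a normal separated $k$-scheme of finite type and let $R$ be admissible. Then $Z_0(U)^0/R$ has a universal regular homomorphism to an algebraic group. It is surjective, and its kernel is uniquely divisible.*

The heart of the proof is $p$-divisibility (§§3–5). It is reduced to affine space, where zero-cycles with modulus form a ring whose reduction mod $p$ can be analysed directly. Once the kernel is divisible, it suffices to bound the exponent of its torsion, and an alteration does this (§6). In §7 we show that the Levine–Weibel relations are admissible.

## 2. Preliminaries

We use the following published results.

**(F1) Generation** [Bo, Prop. 2.2]. Let $W_i\subset G$ be images of varieties under morphisms, each containing $0$. The abstract subgroup they generate is closed and connected, and is a finite sum $\pm W_{i_1}\pm\dots\pm W_{i_r}$.

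**(F2) Generalized Jacobians** [Se, Chs. III, V]. Let $\mathfrak m$ be an effective divisor on $\bar C$, and put $C=\bar C\setminus|\mathfrak m|$. Then $CH_0(\bar C|\mathfrak m)^0=J_{\mathfrak m}(k)$ for an algebraic group $J_{\mathfrak m}$.

- Every morphism $C\to G$ kills $R(\bar C|\mathfrak m)$ for some $\mathfrak m$ with the given support. For any such $\mathfrak m$ it induces an algebraic homomorphism $J_{\mathfrak m}\to G$.
- For $\mathfrak n\ge\mathfrak m$, the map $J_{\mathfrak n}\to J_{\mathfrak m}$ is a separable surjection with connected kernel.
- $J_{\mathfrak m_{\rm red}}$ is semi-abelian, and $\ker(J_{\mathfrak m}\to J_{\mathfrak m_{\rm red}})$ is unipotent.
- Invariant $1$-forms on $J_{\mathfrak m}$ pull back to $H^0(\bar C,\Omega^1(\mathfrak m))$.

**(F3) Alterations** [dJ, Thm. 7.3]. A proper variety $X$ has an alteration $Y\to X$ with $Y$ smooth and projective, together with a finite group $\Delta$ of $X$-automorphisms of $Y$ such that $k(Y)^\Delta/k(X)$ is purely inseparable.

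**(F4) The smooth case** [Kr, Thm. 1.2, Cor. 1.4]. Let $E$ be an effective divisor on a smooth projective variety $Y$. There is a regular homomorphism from $CH_0(Y|E_{\rm red})^0$ to a semi-abelian variety which is bijective on torsion. For $n$ invertible in $k$, the map $CH_0(Y|E)[n]\to CH_0(Y|E_{\rm red})[n]$ is bijective.

Let $M$ be an abelian group. A function $\phi:V(k)\to M$ is *bounded* if its linear extension kills $R(X|D)$ for some pair for $V$. This is a pointwise form of the reciprocity condition of [KSY]. Write $mD$ for the subscheme defined by $I_D^m$.

**Lemma 2.1.**

(a) *Let $h:V'\to V$ be a morphism, and let $(X',D')$ and $(X,D)$ be pairs for $V'$ and $V$. Then $h_*R(X'|mD')\subset R(X|D)$ for $m\gg0$. Hence sums and pull-backs of bounded functions are bounded, and boundedness can be tested on the multiples of any one pair.*

(b) *If $q:W\to V$ is finite and flat and $\phi$ is bounded on $W$, then the trace $v\mapsto\phi(q^*[v])$ is bounded.*

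*Proof.* (a) Let $Z\subset X'\times X$ be the closure of the graph of $h$. The preimage of $D$ in $Z$ lies set-theoretically in that of $D'$. So $I_{D'}^m\mathcal O_Z\subset I_D\mathcal O_Z$ for large $m$. Every curve in $(X',D')$ lifts to $Z$, which gives the claim.

(b) Take a pair $(X,D)$ for $V$ and extend $q$ to $\bar q:\bar W\to X$, with $\bar W$ proper and $W$ dense in it. Since $q$ is proper, $\bar q^{-1}(V)=W$. By (a) we may assume that $\phi$ kills $R(\bar W|\bar q^{-1}D)$.

For a curve $\nu$ in $(X,D)$, let $\nu_j:\bar C_j\to\bar W$ be the completed normalized components of $\nu^{-1}(V)\times_VW$, with multiplicities $e_j$. If $f\equiv1\bmod\nu^*D$, then
$$q^*\nu_*\operatorname{div}f=\sum e_j\,\nu_{j*}\operatorname{div}(f|_{\bar C_j})\in R(\bar W|\bar q^{-1}D).\qquad\square$$

**Lemma 2.2.** *Let $\nu_i:\bar C_i\to X$ be finitely many curves, with nonconstant functions $f_i$. Let $S\subset\mathbb P^1$ be a nonempty open set with $\nu_i(f_i^{-1}S)\subset U$, and put $z(t)=\sum\nu_{i*}f_i^*[t]$. Then the cycles $z(t)-z(t')$, for $t,t'\in S$, generate a connected group. In particular, $R(X|D)$ and $R^S(U)$ are admissible.*

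*Proof.* Normalize $S$ in a finite normal extension of $k(t)$ containing all the $k(\bar C_i)$. Over the resulting curve $S'$, each divisor $\bar C_i\times_{\mathbb P^1}S'\subset\bar C_i\times S'$ is a sum of graphs. So $z$ becomes a family on $S'$, and $S'\to S$ is surjective.

For the last assertion, take a single curve and function $f$, and $S=\mathbb P^1\setminus\{1\}$. Then $z(t)-z(t')=\nu_*\operatorname{div}(\mu\circ f)$, where $\mu$ is the Möbius map with zero $t$, pole $t'$ and $\mu(1)=1$. The function $\mu\circ f$ satisfies the same congruence as $f$. $\square$

Call $\phi:V(k)\to M$ *algebraic* if $\phi=c+\lambda\circ g$, where $c\in M$, $g:V\to G$ is a morphism to an algebraic group, and $\lambda:G(k)\to M$ is a homomorphism of abstract groups. Sums and pull-backs of algebraic functions are algebraic.

A *cover* is a dominant, generically finite morphism of varieties. Call $\phi$ *generically algebraic* if it becomes algebraic on some cover.

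## 3. Bounded functions on affine space

In this section $p>0$. Give $Z_0(\mathbb A^n)$ the ring structure $[a][b]=[ab]$, using coordinatewise multiplication. Let $H\subset\mathbb P^n$ be the hyperplane at infinity.

For a curve $\nu$ with coordinates $x_1,\dots,x_n$, the multiplicity of $\nu^*H$ at $Q$ is $\max(0,-v_Q(x_1),\dots,-v_Q(x_n))$. Multiplying the coordinates by constants does not increase it. So $R(\mathbb P^n|mH)$ is an ideal, and
$$\Lambda_{n,m}=CH_0(\mathbb P^n|mH)/p$$
is a commutative $\mathbb F_p$-algebra. The case $n=1$ is the classical decomposition of big Witt vectors.

**Lemma 3.1.** *The map $[x]\mapsto(1,(x^j)_j)$ is a ring isomorphism*
$$\Lambda_{1,m}\cong\mathbb F_p\times\prod_{0<j<m,\ p\nmid j}k .$$

*Proof.* Let $s$ be the reciprocal of the coordinate. Send $\sum n_i[x_i]$ to its degree and to $u=\prod(1-x_is)^{n_i}$. This identifies $CH_0(\mathbb P^1|m\infty)$ with $\mathbb Z\times(1+sk[s]/(s^m))$.

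We have $-su'/u=\sum_{j\ge1}P_js^j$, where $P_j=\sum n_ix_i^j$ and $P_{pj}=P_j^p$. So the map in the statement is well defined, and it is clearly multiplicative.

Suppose $P_j=0$ for all $j<m$ prime to $p$. Then $su'\equiv0\bmod s^m$, so $u$ is a $p$-th power modulo $s^m$. This gives injectivity. For $u=1-cs^j$ we have $P_i=0$ for $i<j$ and $P_j=jc$. This gives surjectivity. $\square$

For a commutative $\mathbb F_p$-algebra $\Lambda$, "locally" will mean "in each factor of a decomposition of $\Lambda$ into finitely many nonzero rings". A bounded multiplicative map $e:k\to\Lambda$ with $e(1)=1$ induces a ring homomorphism $\Lambda_{1,m}\to\Lambda$ for some $m$. Lemma 3.1 therefore gives:

$(\ast)$ *Locally, either $e=1$, or $e(x)=\rho(x)^j$ for a ring homomorphism $\rho:k\to\Lambda$ and some $j\geq1$ prime to $p$.*

**Lemma 3.2.** *Let $\sigma,\tau:k\to\Lambda$ be ring homomorphisms such that $x\mapsto\sigma(x)\tau(x)$ is bounded on $\mathbb A^1$. Then locally $\tau(x)=\sigma(x^{p^r})$ for some $r\in\mathbb Z$.*

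*Proof.* Apply $(\ast)$ to $e=\sigma\tau$. Since $e(0)=0$, we may assume that $\Lambda$ is a nonzero $k$-algebra, via $\rho$, in which $\sigma(x)\tau(x)=x^j$. Replacing $x$ by $x+1$ gives
$$\sigma(x)+\tau(x)=(x+1)^j-x^j-1 .$$
If $j=1$, then $\sigma+\tau=0$. Taking $x=1$ gives $p=2$, so $\sigma=\tau$.

If $j>1$, the right side is an additive polynomial of degree $j-1$. So $q=j-1$ is a power of $p$, possibly $1$, and the right side equals $x+x^q$. Put $\alpha(x)=\sigma(x)-x$ and $\beta(x)=\sigma(x)-x^q$. These maps are additive, and
$$\alpha\beta=\sigma^2-(\sigma+\tau)\sigma+\sigma\tau=0 .$$

If $q=1$, then $\alpha(x)^2=0$, so $\alpha(x^p)=\alpha(x)^p=0$. Since $k$ is perfect, $\alpha=0$, and hence $\sigma=\tau$.

If $q>1$, choose $x_0$ with $x_0^q\ne x_0$. The elements $\alpha(x_0)$ and $\beta(x_0)$ have product zero and invertible difference. So $\Lambda=\Lambda/(\alpha(x_0))\times\Lambda/(\beta(x_0))$. Polarizing $\alpha\beta=0$ gives
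$$\alpha(x)\beta(x_0)+\alpha(x_0)\beta(x)=0 .$$
In the first factor $\beta(x_0)$ is a unit, so $\alpha=0$ and $(\sigma(x),\tau(x))=(x,x^q)$. In the second factor, likewise, $(\sigma(x),\tau(x))=(x^q,x)$. $\square$

**Proposition 3.3.** *If $pM=0$, every bounded function $\phi:k^n\to M$ has the form $c+\sum_w\lambda_w(x^w)$, with finitely many monomials $x^w$ and additive maps $\lambda_w:k\to M$. In particular, $\phi$ is algebraic.*

*Proof.* The function $\phi$ factors additively through some $\Lambda_{n,m}$. So it suffices to treat the bounded function $x\mapsto[x]\in\Lambda_{n,m}$, and we may work locally.

Write $[x]=\prod e_i(x_i)$, where $e_i(t)=[(1,\dots,t,\dots,1)]$. By $(\ast)$ we may assume $e_i(t)=\sigma_i(t)^{j_i}$ with $p\nmid j_i$ for $i$ in a set $I$, and $e_i=1$ for $i\notin I$. If $I$ is empty, the function is constant.

Let $a\ne b$ be in $I$ and put $N=j_aj_b$. The function
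$$t\mapsto e_a(t^{j_b})e_b(t^{j_a})=\sigma_a(t^N)\sigma_b(t^N)$$
is a pull-back of $x\mapsto[x]$, so it is bounded. Its trace along $t\mapsto t^N$ is $N\sigma_a\sigma_b$. Since $p\nmid N$, the function $\sigma_a\sigma_b$ is bounded.

By Lemma 3.2, locally there is one homomorphism $\sigma$ with $\sigma_i(t)=\sigma(t^{p^{r_i}})$ and $r_i\geq0$ for all $i\in I$. Then $[x]=\sigma(x^w)$ for a monomial $x^w$. $\square$

## 4. Bounded functions on any variety

**Theorem 4.1.** *Let $\ell$ be a prime with $\ell M=0$. Every bounded function from a variety $V$ to $M$ is generically algebraic.*

*Proof.* If $\ell\ne p$, generalized Jacobians are $\ell$-divisible. The function is then constant on every curve, hence constant.

Let $\ell=p$. We prove the following by induction on $d=\dim V$:

> For every $n$ and every bounded $\phi$ on $V\times\mathbb A^n$, there is a cover $V'\to V$ such that $\phi$ is algebraic on $V'\times\mathbb A^n$.

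The case $d=0$ is Proposition 3.3. Let $d\ge1$.

*Step 1: a fibration in curves.* Let $\Omega$ be an algebraic closure of $k(V)$. Let $K\subset\Omega$ be an algebraically closed subfield of transcendence degree $d-1$ over $k$. Then $K\cdot k(V)$ is the function field of a smooth projective curve $\bar C$ over $K$.

Spread this curve out and replace $V$ by a cover. We may then assume
$$V=\bar{\mathcal C}\setminus\textstyle\bigcup_j Q_j(S),$$
where $\dim S=d-1$, the map $\bar{\mathcal C}\to S$ is a smooth projective family with geometric generic fibre $\bar C$, and the $Q_j$ form a nonempty finite set of disjoint sections. We may also assume that $V\to S$ has a section $c_0$.

Apply Lemma 2.1(a) to a compactification of $\bar{\mathcal C}\times\mathbb A^n$, with the reduced complement of $V\times\mathbb A^n$ as boundary. This gives a divisor $\mathfrak m=m\sum Q_j$ such that
$$\phi(-,y)\text{ kills }R(\bar{\mathcal C}_s|\mathfrak m_s)\quad\text{for all }s\in S,\ y\in\mathbb A^n.\tag{1}$$
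Property (1) persists when $S$ is replaced by a cover.

*Step 2: the generic fibre.* Let $J=J_{\mathfrak m}$ be the generalized Jacobian of $\bar C$ over $K$, and let $N=\ker(J\to J_{\mathfrak m_{\rm red}})$. For $t\in K(\bar C)$ with a pole at every $Q_j$, there is a morphism
$$\gamma_t:\mathbb A^1_K\to N,\qquad x\mapsto t^*[x]-t^*[0]=\operatorname{div}(1-x/t).$$
Every nonzero element of $N(K)$ is the class of some $\operatorname{div}f$ with $f(Q_j)=1$ for all $j$. It equals $\gamma_t(1)$ for $t=1/(1-f)$. By (F1) there are $t_1,\dots,t_r$ and signs $\epsilon_i$ such that $\sum\epsilon_i\gamma_{t_i}:\mathbb A^r_K\to N$ is surjective.

Since $J/N$ is semi-abelian, $J(\Omega)=N(\Omega)+pJ(\Omega)$. So the generic point $\eta\in\bar C(\Omega)$ satisfies an identity of divisors
$$[\eta]-[c_0]=\sum_i\epsilon_i\big(t_i^*[x_i]-t_i^*[0]\big)+pz+\operatorname{div}f\tag{2}$$
on $\bar C_\Omega$. Here $x_i\in\Omega$, the cycle $z$ avoids the $Q_j$, and $f\equiv1\bmod\mathfrak m$.

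*Step 3: spreading out.* Replace $S$ by a cover, so that each $t_i$ extends to a finite flat $S$-morphism $\bar{\mathcal C}\to\mathbb P^1_S$ sending the $Q_j$ to $\infty$. By Lemma 2.1(b), the functions
$$\psi_i(s,x,y)=\phi(t_{i,s}^*[x],y)$$
are bounded on $S\times\mathbb A^{n+1}$.

The data in (2) are defined over a finite extension of $k(V)$. So there is a cover $\eta:V'\to V$, with induced map $s:V'\to S$, such that the $x_i$ are regular on $V'$ and both (2) and the congruence for $f$ specialize to every point $v\in V'$. Applying $\phi(-,y)$, and using (1) and $pM=0$, we get
$$\phi(\eta(v),y)=\phi(c_0(s(v)),y)+\sum_i\epsilon_i\big(\psi_i(s(v),x_i(v),y)-\psi_i(s(v),0,y)\big).$$
By induction, the $\psi_i$ and $(s,y)\mapsto\phi(c_0(s),y)$ become algebraic over one cover $S'\to S$. A component of $V'\times_SS'$ dominating $V'$ is then the required cover. $\square$

## 5. Descent

The next argument is related to the treatment of finite-dimensional Chow groups in [ESV, §7]. It needs no countability hypothesis.

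**Proposition 5.1.** *Let $U$ be a normal variety and let $\phi:U(k)\to M$ be bounded and generically algebraic. Then $\phi=c+\lambda\circ g$ for a morphism $g:U\to G$ that kills every connected subgroup of $Z_0(U)^0$ killed by $\phi$.*

*Proof.* Start with $\phi=c+\lambda\circ g$ on a cover $V\to U$. We may assume that $k(V)/k(U)$ is normal and that its automorphism group $\Delta$ acts on $V$ over $U$. Put $\Gamma=\ker\lambda$.

Divide $G$ by the largest closed connected subgroup contained in $\Gamma$. By (F1) we then have:

$(\dagger)$ *A morphism from a variety to $G$ with values in a coset of $\Gamma$ is constant.*

This property survives any isogeny of $G$ through which $\lambda$ factors.

*Descent to an open set.* For $\delta\in\Delta$, the map $g\circ\delta-g$ has values in $\Gamma$, so it is constant. These constants define a homomorphism $\Delta\to\Gamma$. Divide $G$ by its finite image. Then $g$ is defined over $k(V)^\Delta$, which is purely inseparable over $k(U)$.

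If $p>0$, compose $g$ with a power of the relative Frobenius of $G$, which is bijective on points. We obtain a dense open $U_0\subset U$ and a morphism $g:U_0\to G$ with $\phi=c+\lambda\circ g$ on $U_0$.

*Extension along curves.* Let $\nu:C\to U$ be a morphism from a smooth connected curve, with $C_0=\nu^{-1}(U_0)\neq\emptyset$. The bounded function $\phi\nu$ induces a homomorphism $J_{\mathfrak m}(k)\to M$, with $|\mathfrak m|=\bar C\setminus C$. The morphism $g\nu$ induces $\tilde g:J_{\mathfrak n}\to G$, with $\mathfrak n\ge\mathfrak m$ and $|\mathfrak n|=\bar C\setminus C_0$.

The map $\lambda\tilde g$ is the composite $J_{\mathfrak n}(k)\to J_{\mathfrak m}(k)\to M$. So $\tilde g$ sends the connected group $\ker(J_{\mathfrak n}\to J_{\mathfrak m})$ into $\Gamma$, and therefore kills it. Hence $\tilde g$ factors through $J_{\mathfrak m}$. Thus $g\nu$ extends to $C$, and $\phi\nu=c+\lambda g\nu$ on all of $C$.

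*Extension to $U$.* Let $\bar G$ be a compactification of $G$, and let $Z\subset U\times\bar G$ be the closure of the graph of $g$. Every point $(u,\gamma)\in Z$ lies on a curve in $Z$ meeting the graph. By the previous step, $\gamma\in G$ and $\phi(u)=c+\lambda(\gamma)$.

By $(\dagger)$, the proper birational map $Z\to U$ has finite fibres. Since $U$ is normal, it is an isomorphism. So $g$ extends to $U$, and $\phi=c+\lambda\circ g$ there.

Finally, suppose $\phi$ kills $\partial z$ for a family $z$. Then the morphism $s\mapsto g(z(s))$ has values in a coset of $\Gamma$. It is constant by $(\dagger)$, so $g$ kills $\partial z$. $\square$

## 6. Proof of Theorem C

**Lemma 6.1.** *Let $R'\subset R$ be admissible subgroups of $Z_0(U)^0$. If Theorem C holds for $R'$, it holds for $R$.*

*Proof.* Let $a':A'\to G'(k)$ be universal for $R'$, with kernel $T'$. Put $B=R/R'\subset A'$.

Any two points of a variety lie in the image of a smooth connected curve. So $R$ is a sum of groups $\partial z$ for families over such curves. By Lemma 2.1(a) and (F2), $B$ is a directed union of images of homomorphisms $j:J(k)\to A'$, where $J$ is a product of generalized Jacobians and $a'j$ is algebraic.

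It follows that $H=a'(B)$ is closed and connected. The group $G'/H$ is then the universal regular quotient for $R$, with kernel $T'/(T'\cap B)$. It suffices to show that $T'\cap B$ is divisible.

We have $T'\cap\operatorname{im}j=j(L)$, where $L=\ker(a'j)(k)$. The descending chain of closed subgroups $n!L$ stabilizes, so $L/L_{\rm tors}$ is divisible. Since $T'$ is torsion-free, $j(L)$ is a quotient of $L/L_{\rm tors}$, and so it is divisible. $\square$

We may therefore assume $R=R(X|D)$. This group splits over the components of $U$, so we may assume that $U$ is a variety, of positive dimension. Replacing $X$ by the blow-up along $D$ of the closure of $U$ does not change $R$. So we may take $X$ integral and $D$ Cartier.

Put $A=CH_0(X|D)^0$ and fix $u_0\in U$. Choose $\pi:Y\to X$ and $\Delta$ as in (F3). Put $E=\pi^*D$ and $V=Y\setminus E$. Then $\pi_*R(Y|E)\subset R$.

### Step 1. Existence of the Albanese group

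This is the usual method of bounding the dimension; compare [ESV, Ru]. Choose finitely many curves $\nu_i:\bar C_i\to Y$ meeting $V$ such that:

- $\bar C_1$ is a general complete intersection of very ample divisors;
- no nonzero form in the finite-dimensional space $H^0(Y,\Omega^1(E))$ pulls back to zero on every $\bar C_i$.

Let $J=\prod J_{\nu_i^*E}$, with its natural map $j:J(k)\to A$. By (F1), the image of a regular homomorphism is an algebraic group. We claim that for every surjective regular $a:A\to G(k)$, the algebraic homomorphism $aj:J\to G$ is surjective.

Otherwise its cokernel has a quotient $G'$ that is a nonzero abelian variety, $\mathbb G_m$ or $\mathbb G_a$. The induced morphism $h:V\to G'$ is nonconstant, kills $R(Y|E)$, and is constant on each of the chosen curves. Each case leads to a contradiction.

- If $G'$ is an abelian variety, $h$ extends to $Y$. The pull-back of a very ample bundle is globally generated and has degree $0$ on $\bar C_1$. It is therefore trivial, and $h$ is constant.
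- If $G'=\mathbb G_m$, then $\operatorname{div}h$ is supported on $E$ and restricts to zero on $\bar C_1$. This curve meets every component of $E$, and never two at the same point. So $\operatorname{div}h=0$, and $h$ is constant.
- If $G'=\mathbb G_a$, we may extract $p$-th roots and assume $dh\neq0$. Applying (F2) to curves transversal to the components of $E$, at general points and in general directions, gives $dh\in H^0(Y,\Omega^1(E))$. This contradicts the choice of the $\bar C_i$.

Now choose a surjective regular $a:A\to G(k)$ for which the scheme-theoretic kernel of $J\to G$ is minimal. This is possible because $J$ is noetherian. For any regular $a'$, minimality shows that the image of $(a,a')$ projects isomorphically onto $G$. So $a$ is universal. Put $T=\ker a$.

Since $R$ is connected, Proposition 5.1 and universality give:

$(\ddagger)$ *If $\chi:A\to M$ is a homomorphism and $u\mapsto\chi([u]-[u_0])$ is generically algebraic, then $\chi(T)=0$.*

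### Step 2. $T$ is divisible

By (F1), there are a product $W$ of open curves $\nu_i^{-1}(V)$, a surjective morphism $\theta:W\to J$, and a family $w$ on $U$ parametrized by $W$, such that $j\theta(b)$ is the class of $w(b)$.

The closed set
$$\{(u,b)\in U\times W:\ a([u]-[u_0])=aj\theta(b)\}$$
surjects onto $U$. Choose a subvariety $U'$ of it that is a cover of $U$. On $U'$, the function
$$\psi(u,b)=[u]-[u_0]-w(b)\in A$$
takes values in $T$. It is bounded by Lemma 2.1(a).

Let $\ell$ be any prime. By Theorem 4.1, the reduction of $\psi$ in $T/\ell T$ is generically algebraic. On $U'$ we have $[u]-[u_0]=\psi+j\theta$, and $j\theta$ is algebraic. So $(\ddagger)$ applies to the projection $A\to A/\ell T$, and gives $T=\ell T$.

Thus $T$ is divisible, and so is $T_{\rm tors}$. It remains to show that some positive integer kills $T_{\rm tors}$.

### Step 3. Theorem C for $(Y,E)$

Steps 1 and 2 apply to $(Y,E)$. Let $T_Y$ be its Albanese kernel. By the first part of (F4), $(T_Y)_{\rm tors}$ maps to zero in $CH_0(Y|E_{\rm red})$.

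If $p=0$, the second part of (F4) gives $(T_Y)_{\rm tors}=0$.

If $p>0$, choose a power $q$ of $p$ with $E\le qE_{\rm red}$. Since $f^q-1=(f-1)^q$, the kernel of $CH_0(Y|E)\to CH_0(Y|E_{\rm red})$ is killed by $q$. So the divisible group $(T_Y)_{\rm tors}$ is zero.

### Step 4. Transfer to $(X,D)$

Let $R_V$ be the sum of the groups $\partial w$, over all families $w$ on $V$ with $\pi_*\partial w\subset R$. It is connected, and it contains $R(Y|E)$ by Lemma 2.2. Put $A_V=Z_0(V)^0/R_V$. By Step 3 and Lemma 6.1, the universal regular map $a_V$ on $A_V$ has torsion-free kernel.

Consider the Stein factorization of $V\to U$. Its finite part is the normalization of the normal variety $U$ in the normal extension $k(Y)/k(X)$. So $\Delta$ permutes transitively the connected components of each fibre $\pi^{-1}(u)$. Two points in one such component are congruent modulo $R_V$. Hence
$$\pi^*[u]=\sum_{\delta\in\Delta}[\delta v]\in Z_0(V)/R_V,\qquad v\in\pi^{-1}(u),$$
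does not depend on $v$.

We check that $\pi^*R=0$. Let $z=\sum n_i[c_i]$ be a family over $S$ with $\partial z\subset R$. Since $V\to U$ is proper and surjective, there is a proper surjection of varieties $S'\to S$ over which all the $c_i$ lift to maps $\tilde c_i:S'\to V$. The family $w=\sum_{i,\delta}n_i[\delta\tilde c_i]$ represents $\pi^*z$ and satisfies $\pi_*w=|\Delta|z$. So $\partial w\subset R_V$, that is, $\pi^*\partial z=0$.

We obtain $\pi^*:A\to A_V$ with $\pi_*\pi^*=|\Delta|$. The function $u\mapsto a_V\pi^*([u]-[u_0])$ becomes a morphism on $V$. By $(\ddagger)$, $\pi^*T\subset\ker a_V$. So $\pi^*$ kills $T_{\rm tors}$, and therefore $|\Delta|\,T_{\rm tors}=0$. This proves Theorem C. $\square$

### Proof of Theorem B

Part 1 follows from Theorem C and Lemma 2.2.

For part 2, apply Theorem C to $R^S(U)$. Its universal regular quotient is generated by images of groups $J_{\mathfrak m_{\rm red}}$, so it is semi-abelian. Conversely, every morphism from $U$ to a semi-abelian variety $G$ kills $R^S(U)$, because every morphism $\mathbb A^1\to G$ is constant. So this quotient is Serre's Albanese variety.

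For part 3, the group $B=R^S(U)/R(X|D)$ is generated by images of the unipotent groups $\ker(J_{\mathfrak m}\to J_{\mathfrak m_{\rm red}})$. It is therefore torsion, and by part 1 it injects into $\mathrm{Alb}(X|D)(k)$. Its image is closed, connected and unipotent. By the proof of Lemma 6.1 and part 2, the quotient by this image is semi-abelian. So the image is the unipotent radical. $\square$

## 7. The Levine–Weibel relations are admissible

Let $X$ be reduced and projective of dimension $d\geq1$. As in [BS, ESV], let $\Sigma$ be the union of the singular locus and the components of dimension less than $d$. Put $U=X\setminus\Sigma$.

A *Cartier curve* is a reduced, purely one-dimensional closed subscheme $C\subset X$ such that $C\cap\Sigma$ is finite and $C$ is cut out by a regular sequence at each point of $C\cap\Sigma$. The group $R^{LW}$ is generated by the divisors of functions $f$ on such curves that are units at $C\cap\Sigma$ and at the generic points. Allowing non-reduced curves gives the same group [ESV, Lemma 1.3]. By definition, $A_0(X)=Z_0(U)^0/R^{LW}$.

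The group $R^{LW}$ is connected. To see this, apply Lemma 2.2 to the components of $C$ on which $f$ is nonconstant. Take for $S$ the complement of $f(C\cap\Sigma)$ and of the values of $f$ on the other components. Then $0,\infty\in S$, and each $\mu\circ f$ with $\operatorname{div}\mu$ supported in $S$ is again a unit at the required points.

So Theorem A follows from Theorem C once we find $D$, with support $\Sigma$, such that $R(X|D)\subset R^{LW}$. We use a moving lemma in the style of [BS, §2] and [Le].

**Lemma 7.1.** *Let $d\ge2$, and let $P$ be a smooth projective curve. Put $X'=X\times P$, $\Sigma'=\Sigma\times P$ and $U'=U\times P$. Let $C'\subset X'$ be a closed subscheme of dimension one with $C'\cap\Sigma'$ finite. Let $B$ consist of $C'\cap\Sigma'$ and the generic points of $C'$. Suppose the ideal of $C'$ is generated by $d$ elements at each point of $B$. Then for every $F\in\mathcal O_{C',B}^\times$,*
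$$\mathrm{pr}_{X*}\operatorname{div}_{C'}F\in R^{LW}.$$

Here the divisor is summed over the one-dimensional components, with their multiplicities.

*Proof.* Fix a projective embedding of $X'$.

*Reduction to a complete intersection.* Choose general forms $g_1,\dots,g_d$ of large degree in the ideal of $C'$. They generate this ideal at the points of $B$. Their zero scheme $V(g)$ has dimension one and meets $\Sigma'$ in a finite set. Its additional components avoid $B$, so we can extend $F$ by $1$ on them. We may thus assume $C'=V(g)$.

Write $F=h/h'$, for forms $h,h'$ of equal degree vanishing at no point of $B$. Then
$$V(g_1,\dots,g_d,hh')\text{ is a finite subset of }U'.\tag{3}$$
For any forms $g_i$ satisfying (3), write $[g,h]$ for the cycle of $V(g_1,\dots,g_d,h)$. Since $U'$ is smooth of dimension $d+1$, this symbol turns products in each entry into sums. Also $\operatorname{div}F=[g,h]-[g,h']$. We show that (3) alone implies $\mathrm{pr}_{X*}([g,h]-[g,h'])\in R^{LW}$.

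*Raising degrees.* By (3), the projective scheme $V(g_2,\dots,g_d,hh')$ has dimension at most one and meets $\Sigma'$ in a finite set. So for a general form $b$ of large degree, (3) still holds when $g_1$ is replaced by $b$ or by $g_1b$. Using additivity in each entry in turn, we may assume $\deg g_i>\deg hh'$ for all $i$.

*Moving.* Replace each $g_i$ by $g_i+a_ihh'$, where $a_i$ is a general form of the appropriate positive degree. This preserves (3), $[g,h]$ and $[g,h']$. Put $\Gamma=V(g)$ and $W=X'\setminus V(hh')$. By (3), $\Gamma\cap\Sigma'\subset W$ and $\Gamma\setminus W$ is finite.

On $W$, the new $g_i$ are general members of linear systems that embed $W$. By Bertini's theorem [Jo, Thm. 6.3], $\Gamma\cap W$ is reduced, is cut out by a regular sequence, has dimension at most one, and meets $\Sigma'$ in a finite set.

Consider the length-two subschemes of $W$ contained in a fibre $\{x\}\times P$ with $x\in\Sigma$. They form a family of dimension at most $(d-1)+2$. Containing a given one imposes $2d$ independent affine-linear conditions on $(a_i)$. Since $2d>d+1$, a general $\Gamma$ contains none of them.

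So the proper map $\Gamma\to X$ has fibres of length at most one over $\Sigma$. It is therefore a closed immersion over a neighbourhood of $\Sigma$. It is also a local complete intersection morphism, being a regular immersion followed by a smooth map. Hence it is a regular immersion there [Fu, B.7.6].

The one-dimensional part of the reduced image of $\Gamma$ is thus a Cartier curve. The cycle $\mathrm{pr}_{X*}([g,h]-[g,h'])$ is the divisor on it of the norm of $h/h'$, which is a unit along $\Sigma$. $\square$

**Proposition 7.2.** *There is a closed subscheme $D\subset X$ with support $\Sigma$ such that $R(X|D)\subset R^{LW}$.*

*Proof.* If $d=1$, define $D$ by the product of $I_\Sigma$ and the conductor ideal. Given a nonconstant $\nu$ and $f\equiv1\bmod\nu^*D$, take the norm of $f$ to the corresponding component of the normalization, and extend it by $1$ on the other components. The result is a unit on $X$ along $\Sigma$, which proves the claim.

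Let $d\ge2$ and $u\in U$. A general linear projection $\varpi:X\to\mathbb P^d$ is finite, is unramified at $u$, and satisfies $\varpi(u)\notin\varpi(\Sigma)$.

Let $\mathcal A$ be the annihilator of the ideal of the diagonal in $X\times_{\mathbb P^d}X$. Its image $\mathfrak N\subset\mathcal O_X$ under restriction to the diagonal is the Noether different. It is the unit ideal exactly where $\varpi$ is unramified. Define $D_u$ by the ideal $\mathfrak N\cdot I_{\varpi^{-1}\varpi(\Sigma)}$. Then $\Sigma\subset D_u$ and $u\notin D_u$.

*We claim that $R(X|D_u)\subset R^{LW}$.* Let $\nu:\bar C\to X$ be a curve in $(X,D_u)$, and let $f\equiv1\bmod\nu^*D_u$. Put
$$C'=X\times_{\mathbb P^d}\bar C\subset X\times\bar C .$$
This scheme is finite over $\bar C$, is locally cut out by $d$ equations, and meets $\Sigma\times\bar C$ in a finite set. It contains the graph of $\nu$ as a component of multiplicity one.

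Let $O=\mathcal O_{C',B}$ be as in Lemma 7.1, and let $I\subset O$ be the ideal of the graph. Then $O/I$ is the semilocal ring of $\bar C$ at $\nu^{-1}(\Sigma)$ and the generic point. The graph is the preimage of the diagonal under $C'\to X\times_{\mathbb P^d}X$. So $\mathcal AO$ annihilates $I$ and maps onto $\mathfrak N\cdot(O/I)$.

We can therefore lift $f-1$ to an element $\varepsilon\in\mathcal A I_\Sigma O$. The function $F=1+\varepsilon$ has value $1$ at the points over $\Sigma$. It equals $f$ on the graph, and it equals $1$ at all other generic points. So $F\in O^\times$, and $\mathrm{pr}_{X*}\operatorname{div}F=\nu_*\operatorname{div}f$. Lemma 7.1 proves the claim.

Next, for any closed subschemes $D_1,D_2$ of $X$,
$$R(X|D_1\cap D_2)\subset R(X|D_1)+R(X|D_2).\tag{4}$$
For a curve contained in one of the $D_i$ this is clear. Otherwise let $m_i(Q)$ be the multiplicity of $\nu^*D_i$ at $Q$, and let $f\equiv1$ to order $\min(m_1,m_2)$. By weak approximation, write $f=f_1f_2$, where:

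- $f_1\equiv1$ to order $m_1$ at the points with $m_1>m_2$;
- $f_2\equiv1$ to order $m_2$ at the points with $m_2\ge m_1$ and $m_2>0$.

Then $f_i\equiv1\bmod\nu^*D_i$ for both $i$, which proves (4).

Finally, finitely many of the open sets $X\setminus D_u$ cover $U$. By (4), the intersection $D$ of the corresponding $D_u$ has the required property. $\square$

Thus $R^{LW}$ is admissible. By Theorem C, the surjection $A_0(X)\to\mathrm{Alb}(X)(k)$ has uniquely divisible kernel. The snake lemma for multiplication by $n$ gives the two isomorphisms of Theorem A. $\blacksquare$

## References

- [BK] F. Binda, A. Krishna, *Zero cycles with modulus and zero cycles on singular varieties*, Compositio Math. 154 (2018).
- [Bl] S. Bloch, *Torsion algebraic cycles and a theorem of Roitman*, Compositio Math. 39 (1979).
- [Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.
- [BPW] L. Barbieri-Viale, C. Pedrini, C. Weibel, *Roitman's theorem for singular complex projective surfaces*, Duke Math. J. 84 (1996).
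- [BS] J. Biswas, V. Srinivas, *Roitman's theorem for singular projective varieties*, Compositio Math. 119 (1999).
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [ESV] H. Esnault, V. Srinivas, E. Viehweg, *The universal regular quotient of the Chow group of points on projective varieties*, Invent. Math. 135 (1999).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [Ge] T. Geisser, *Rojtman's theorem for normal schemes*, arXiv:1402.1831.
- [GK] M. Ghosh, A. Krishna, *Zero-cycles on normal varieties*, arXiv:2012.11249.
- [Jo] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.
- [KeS] M. Kerz, S. Saito, *Chow group of 0-cycles with modulus and higher-dimensional class field theory*, Duke Math. J. 165 (2016).
- [Kr] A. Krishna, *Torsion in the 0-cycle group with modulus*, Algebra Number Theory 12 (2018), 1431–1469.
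- [KS] A. Krishna, V. Srinivas, *Zero-cycles and K-theory on normal surfaces*, Ann. of Math. 156 (2002).
- [KSY] B. Kahn, S. Saito, T. Yamazaki, *Reciprocity sheaves*, Compositio Math. 152 (2016).
- [Le] M. Levine, *Riemann–Roch for 0-cycles on a singular variety*, arXiv:2609.32599.
- [Ma] V. M. Mallick, *Roitman's theorem for singular projective varieties in arbitrary characteristic*, J. K-Theory 3 (2009).
- [Mi] J. S. Milne, *Zero cycles on algebraic varieties in nonzero characteristic: Rojtman's theorem*, Compositio Math. 47 (1982).
- [Ro] A. A. Roitman, *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. 111 (1980).
- [Ru] H. Russell, *Albanese varieties with modulus over a perfect field*, arXiv:0902.2533.
- [Se] J.-P. Serre, *Algebraic Groups and Class Fields*, Springer, 1988.
- [SS] M. Spieß, T. Szamuely, *On the Albanese map for smooth quasi-projective varieties*, Math. Ann. 325 (2003).
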